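# A law of the logarithm and a limit shape for convex windows of random fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the almost sure asymptotics of the largest sum of an i.i.d. random field over the convex subsets of a large body in three dimensions, which is the critical dimension. Divided by $t^{3/2}(\log t)^{3/4}$, the maximum converges to a universal constant times a maximal affine surface area. Mean zero and finite variance are necessary and sufficient. The optimal windows approach the bodies of maximal affine surface area. We also obtain a law for delayed convex windows under its exact moment condition, and the asymptotics of the isotropic discrepancy of random points in space.

*Keywords:* affine surface area; convex sets; delayed sums; isotropic discrepancy; law of the single logarithm; limit shape; random fields; window

## 1. Introduction

This paper asks how large the sum of an i.i.d. random field over a window can be when the shape of the window is free, and which moment conditions are equivalent to the answer.

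For rectangular windows much is known. Wichura [20] proved the law of the iterated logarithm (LIL) for random fields, and Lai [12] proved a law of the single logarithm (LSL) for delayed sums in one dimension. Let $T_{\mathbf n,\mathbf n+\mathbf n^\alpha}$ be the sum over the rectangle $(\mathbf n,\mathbf n+\mathbf n^\alpha]\subset\mathbf Z_+^d$, where $0<\alpha<1$, and let $|\mathbf n|=n_1\cdots n_d$. Gut and Stadtmüller [8] showed that

$$\limsup_{\mathbf n\to\infty}\frac{|T_{\mathbf n,\mathbf n+\mathbf n^\alpha}|}{\sqrt{2|\mathbf n|^\alpha\log|\mathbf n|}}=\sigma\sqrt{1-\alpha}\ \text{ a.s.}\iff \begin{cases}\mathrm E|X|^{2/\alpha}(\log^+|X|)^{d-1-1/\alpha}<\infty,\\ \mathrm EX=0,\quad \mathrm EX^2=\sigma^2,\end{cases}$$

with $\log^+x=\max\{\log x,1\}$. They also showed that maximizing over the smaller rectangles $(\mathbf n,\mathbf n+\mathbf k]$ does not change the constant. Other rectangles are treated in [9].

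In the plane, even the class of all convex windows is small enough to obey the central limit theorem and the LIL under finite variance. See Alexander and Pyke [1] and Bass [3], and Bolthausen [4] for empirical measures.

In three dimensions this breaks down. Convex sets then form a borderline class, whose entropy integral diverges logarithmically. For the discrepancy of $N$ random points over this class, Stute [17] gave the upper bound $N^{1/2}(\log N)^{3/2}$, and Dudley [7] the lower bound $N^{1/2}(\log N)^{1/2-\varepsilon}$. The exponent $3/4$ was discovered for planar borderline classes by Shor [16] and Leighton and Shor [13]. Talagrand [18] developed majorizing measure methods that give discrepancy estimates of this order, up to constant factors. We claim no novelty for the exponent as such.

Our concern is the limit theorem. We prove that the normalized maximum converges, determine how the limit depends on the domain and the distribution, identify the shape of the optimal windows, and find the exact moment conditions.

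Two other works are related. Otto, Palmieri and Wagner [15] proved logarithmic asymptotics for curves in a Brownian potential, a one-dimensional, first-order relative of our auxiliary problem (2.1). Bárány [2] showed that affine perimeter governs the limit shape of convex lattice polygons.

Section 2 states the main result. Sections 3 and 4 provide tools, and Section 5 contains the proof. Delayed windows and discrepancy are treated in Sections 6 and 7, and Section 8 contains some remarks.

## 2. Setting and main result

Let $X$ and $\{X_{\mathbf k},\mathbf k\in\mathbf Z^3\}$ be i.i.d. Write $|A|$ for the volume (or area) of a set. As is customary for set-indexed sums [1, 3], put

$$S(A)=\sum_{\mathbf k}|A\cap(\mathbf k+[0,1)^3)|\,X_{\mathbf k}.$$

Fix a convex body $\Omega\subset\mathbf R^3$ containing the origin. Let $\mathcal K(\Omega)$ be the space of its nonempty compact convex subsets, which is compact in the Hausdorff metric.

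The *affine surface area* is $\operatorname{as}(K)=\int_{\partial K}G^{1/4}$, where $G$ is the Gauss curvature, defined almost everywhere. It is $0$ if $K$ has no interior. It is upper semicontinuous [14], so that

$$\operatorname{as}^*(\Omega)=\max_{K\in\mathcal K(\Omega)}\operatorname{as}(K)$$

is attained.

To define the constant, let $W$ be white noise on $\mathbf R^3$ and $I=[0,1]^2$. For a function $g$ on $I$, put

$$w(g)=W\{(x,z):0<z<g(x)\}-W\{(x,z):g(x)<z<0\}.$$

For $b\ge3$, call a finite family $\mathcal G\subset C_c^\infty((0,1)^2)$ *$b$-admissible* if $\log\#\mathcal G\le b^2$ and its members satisfy $\|D^2g\|_2\le\log b$ and $\|D^3g\|_2\le b$. Its *value* is

$$\mathrm E\max_{g\in\mathcal G}\Big(w(g)-\int_I(\Delta g)^2\Big).\tag{2.1}$$

Let $\gamma(b)$ be the supremum of the values of $b$-admissible families. Finally, put $\beta(t)=t^{3/2}(\log t)^{3/4}$.

**Theorem 2.1.** *The limit $\gamma=\lim_{b\to\infty}\gamma(b)/\log b$ exists, and $0<\gamma<\infty$. Put $\kappa=\frac43\gamma^{3/4}$. If $\mathrm EX=0$ and $0<\mathrm EX^2=\sigma^2<\infty$, then*

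$$\lim_{t\to\infty}\frac{\max_{K\in\mathcal K(\Omega)}S(tK)}{\beta(t)}=\kappa\,\sigma\operatorname{as}^*(\Omega)\qquad a.s.\tag{2.2}$$

*Moreover, almost surely, every limit point $K$ of the maximizers as $t\to\infty$ satisfies $\operatorname{as}(K)=\operatorname{as}^*(\Omega)$.*

*Conversely, if*

$$P\Big(\limsup_{t\to\infty}\frac{\max_{K\in\mathcal K(\Omega)}|S(tK)|}{\beta(t)}<\infty\Big)>0,\tag{2.3}$$

*then $\mathrm EX^2<\infty$ and $\mathrm EX=0$.*

The mechanism is as follows. Locally, $\partial K$ is the graph of a convex function, and the averages of its Hessian over dyadic squares form a martingale. Affine area is a concave functional of the Hessian, so it decreases along this martingale. Bumps of relative curvature $\theta$ at one scale gain an amount of order $\sqrt\theta$ and use up affine area of order $\theta^2$. With $L$ scales available, the best choice is $\theta\approx L^{-1/2}$. We show that the exact rate of exchange between gain and affine area is determined by (2.1).

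## 3. Preliminaries

The letter $C$ denotes constants whose value may vary.

### 3.1. Convex sets

For a positive semidefinite $2\times2$ matrix $A$, put $\Phi(A)=(\det A)^{1/4}$. This function is concave, and $\Phi(A)\le(\operatorname{tr}A)^{1/2}$. A piece of $\partial K$ that is the graph of a convex function $f$ has affine area $\int\Phi(D^2f)$.

Also, $\operatorname{as}(K)=\int_{S^2}(r_1r_2)^{3/4}$, where the principal radii $r_1,r_2$ are computed almost everywhere from the Hessian of the support function [10]. It follows that $\operatorname{as}^*(\Omega)$ is the supremum of $\operatorname{as}(K)$ over smooth, positively curved bodies in the interior of $\Omega$. To see this, average the support function over small rotations, add a small ball, shrink slightly and apply Fatou's lemma.

By Bronshtein's theorem [5], $\mathcal K(\Omega)$ has $2^{-s}$-nets $\mathcal N_s$ with $\log\#\mathcal N_s\le C2^s$. Let $\rho_sK$ be an element of $\mathcal N_s$ nearest to $K$. Then $K\triangle\rho_sK$ lies in the *shell* of points within $2^{-s}$ of $\partial\rho_sK$. The shell has volume at most $C2^{-s}$. Its dilate by $t$ meets each unit cube in volume at most $Ct2^{-s}$.

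For positive definite $A$, Taylor's formula gives

$$\Phi(A+U)=\Phi(A)+\Phi'(A)U-q_A(U)+O(|U|^3),$$

where

$$q_A(U)=\Phi(A)\Big(\tfrac18\operatorname{tr}\big[(A^{-1}U)^2\big]-\tfrac1{32}\big[\operatorname{tr}(A^{-1}U)\big]^2\Big)$$

is positive definite. Let $\hat A=A/\sqrt{\det A}$. If $g$ has compact support and $\hat g(y)=g(\hat A^{-1/2}y)$, integration by parts yields

$$\int q_A(D^2g)=\tfrac3{32}\,\Phi(A)^{-3}\int(\Delta\hat g)^2.\tag{3.1}$$

### 3.2. Noises

A *noise of intensity $\lambda<\infty$* is $W=\pm\lambda^{-1/2}(\Pi-\lambda\,\mathrm{Leb})$, where $\Pi$ is a Poisson process of intensity $\lambda$ on $\mathbf R^3$. A noise of intensity $\infty$ is white noise. We define $w$ as before, and write $w_Q$ when $x$ is restricted to $Q$. In the following standard facts, the functions $\varphi$ satisfy $|\varphi|\le1$.

**(N1)** For $|s|\le\sqrt\lambda$ we have $\log\mathrm Ee^{sW(\varphi)}\le s^2\|\varphi\|_1$. Hence, for $n$ functions with $\|\varphi\|_1\le v$ and $0<s\le\sqrt\lambda$,
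$$\mathrm E\max|W(\varphi)|\le sv+s^{-1}\log(2n).$$

**(N2)** Let $Y=\max_\varphi(W(\varphi)+c_\varphi)$ over a finite family.

- Multiplying all $\varphi$ by the same indicator does not increase $\mathrm EY$ (Jensen's inequality).
- If all $\varphi$ vanish outside a set of volume $v$, then $\operatorname{Var}Y\le v$ (Poincaré's inequality).
- For white noise, $\log\mathrm Ee^{s(Y-\mathrm EY)}\le s^2\max\|\varphi\|_1$ (Gaussian concentration).
- For a fixed family and fixed $s$, $\log\mathrm Ee^{sY}$ tends to its white noise value as $\lambda\to\infty$, uniformly over subfamilies and constants $c_\varphi$. To see this, normalize $\max c_\varphi=0$ and use the central limit theorem and (N1).

**(N3)** Pulling $W$ back by a bijection with constant Jacobian $J$, and dividing by $\sqrt J$, gives a noise of intensity $\lambda J$. This applies to affine maps and to the shears $(x,z)\mapsto(x,z+f(x))$.

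Up to the end of Section 5.3, $L$ is an integer tending to infinity, and $W=W_L$ is a noise of intensity at least a constant times $L^316^L$. A sequence of finite families is *small* if the logarithms of their cardinalities are $O(4^L)$. We put

$$\Lambda=(\log4^L)^{3/4},$$

and write $\gamma_-$ and $\gamma_+$ for the lower and upper limits of $\gamma(b)/\log b$.

## 4. Discretization and exponential bounds

Let $\mathcal F_L$ be small families of smooth convex functions on $I$, with $|f|+|\nabla f|$ uniformly bounded. Put $\theta=L^{-1/2}$.

A dyadic square $Q\subset I$ of level $k$ has side $r=2^{-k}$ and lower left corner $x_Q$. Averages over $Q$ are written $\langle\cdot\rangle_Q$. Unless otherwise stated, sums over $Q$ run over all levels $0\le k<L$.

For $f\in\mathcal F_L$, put $H_Q=\langle D^2f\rangle_Q$, and let $H_k$ equal $H_Q$ on each square $Q$ of level $k$. This is a martingale of positive semidefinite matrices, and $|H_I|\le C$. Let $m_Q$ be the smallest power of $2$ that is at least $1+\operatorname{tr}H_{Q'}$ for all dyadic $Q'\supset Q$. By Doob's inequality,

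$$\Big|\bigcup\{Q:m_Q\ge m\}\Big|\le C/m.\tag{4.1}$$

Let $\Psi(H)=\sum_u(1+u^THu)^{3/4}$, summed over $u=(1,0),(0,1),(1,1)/\sqrt2$. Define

$$e_i(Q)=\Psi(H_Q)-\langle\Psi(H_{k+i})\rangle_Q,\qquad \omega(Q)=\sum_{i\ge1}2^{-i/2}\langle|H_{k+i}-H_{k+i-1}|\rangle_Q,$$

and $\zeta_Q=1+\omega(Q)/(\theta m_Q)$.

There is a unique quadratic polynomial whose value, gradient and Hessian have the same averages over $Q$ as those of $f$. Round it to a polynomial

$$P_Q(x)=\theta r^2p\big((x-x_Q)/r\big),\qquad p\text{ quadratic with integer coefficients}.$$

This lattice of polynomials is contained in the corresponding lattice for each child of $Q$. Let $F_k$ equal $P_Q$ on each square of level $k$. The *label* of $Q$ consists of $P_Q$ and the polynomials of its four children. There are at most $e^{CL}$ possible labelled squares.

The first lemma is a weighted square function estimate, in the spirit of Dorronsoro [6].

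**Lemma 4.1.** *For $f\in\mathcal F_L$,*

$$\langle|H_{k+i}-H_Q|\rangle_Q^2\le Cm_Q^{5/4}e_i(Q),\qquad\sum_Q|Q|e_i(Q)\le Ci,\tag{4.2}$$

$$\sum_Q|Q|\,m_Q^{3/4}\zeta_Q^2\le CL,\tag{4.3}$$

$$\langle|f-P_Q|\rangle_Q\le C|Q|(\theta+\omega(Q)),\qquad\sup_Q|F_{k+1}-F_k|\le C\theta|Q|m_Q\zeta_Q.\tag{4.4}$$

**Proof.** For $y>-1$ we have $\min(y^2,|y|)\le C(1+\frac34y-(1+y)^{3/4})$. Apply this with
$$1+y=\frac{1+u^TH_{k+i}u}{1+u^TH_Qu}.$$
Then $\langle y\rangle_Q=0$ and $\langle|y|\rangle_Q\le2$, so $\langle|y|\rangle_Q^2\le C\langle\min(y^2,|y|)\rangle_Q$. This gives the first part of (4.2). The second follows by telescoping.

Consequently $\sum_Q|Q|m_Q^{-5/4}\omega(Q)^2\le C$. By (4.1), $\sum_Q|Q|m_Q^{3/4}\le CL$. Together these give (4.3).

For (4.4), rescale $Q$ to $I$. Let $h$ be a first derivative of the difference between $f$ and the unrounded polynomial. For $|\psi|\le1$ with mean zero, solve $\Delta v=\psi$ with Neumann boundary conditions. By reflection and elliptic regularity on the torus, $\|\nabla v\|_{C^{1/2}}\le C$. Expanding $\nabla h$ in martingale differences gives

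$$\Big|\int h\psi\Big|=\Big|\int\nabla h\cdot\nabla v\Big|\le C\omega(Q).$$

Since $h$ has mean zero, $\|h\|_1\le C\omega(Q)$. Poincaré's inequality and rounding give the first part of (4.4). The second follows from $\omega(Q')\le C\omega(Q)$ for children $Q'$ and the equivalence of norms on quadratic polynomials. $\square$

The next lemma is a union bound in which each configuration is weighted by the length of its description.

**Lemma 4.2.** *Suppose that to each labelled square $Q$ is attached a random variable $Y\ge0$, determined by the noise in $Q\times\mathbf R$, with $\mathrm Ee^Y\le C$. Let $Y_Q(f)$ be the variable belonging to the label produced by $f$. Then*

$$\mathrm E\max_{f\in\mathcal F_L}\sum_Q|Q|\,m_Q^{1/2}Y_Q(f)\le CL.$$

**Proof.** Fix a level $k$ and a power $m$ of $2$. Only $m\le C4^k$ can occur at this level. The squares with $m_Q=m$ form trees whose roots are disjoint and have total area at most $C/m$.

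Describe these trees down to level $k$ by a prefix-free binary word. Each root and its polynomial take $CL$ bits. For each square in the trees, record which children belong to the tree and how their polynomials differ from that of the parent. By (4.4), this takes $C\log(2m\zeta_Q)$ bits. The length of the word therefore satisfies

$$n_{k,m}(f)\le C+CL\,\#\{\text{roots of level}\le k\}+C\sum_{\text{level}\le k,\ m_Q=m}\log(2m\zeta_Q).$$

The word determines the set $\mathcal T$ of level $k$ squares with $m_Q=m$, together with their labels. For a fixed word, the corresponding variables $Y$ are independent. Kraft's inequality gives

$$\mathrm E\sum_{\text{words}}\exp\Big(\sum_{Q\in\mathcal T}(Y_Q-C)-\text{length}\Big)\le1.$$

Hence $\sum_{\mathcal T}Y_Q(f)\le C\#\mathcal T+n_{k,m}(f)+R_{k,m}$ for all $f$, where $R_{k,m}\ge0$ and $\mathrm ER_{k,m}\le1$.

Multiply by $4^{-k}m^{1/2}$ and sum over $k$ and $m$. The constant terms and the $R_{k,m}$ contribute $O(1)$ in expectation. Since $\sum_{k\ge i}4^{-k}\le2\cdot4^{-i}$, the rest is at most

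$$CL\sum_mm^{-1/2}+C\sum_Q|Q|m_Q^{1/2}\log(2m_Q\zeta_Q),$$

which is $O(L)$ by (4.3). $\square$

Define the *link* $\eta_Q(f)=w_Q(F_{k+1})-w_Q(F_k)$. By (4.4), $\|f-F_L\|_1\le C4^{-L}$. Also, $F_0$ takes at most $CL^3$ values. Thus (N1) gives

$$\mathrm E\max_{f\in\mathcal F_L}\Big|w(f)-\sum_Q\eta_Q(f)\Big|=O(\log L).\tag{4.5}$$

**Lemma 4.3.** *There is a random variable $\Xi$ with $\mathrm E\Xi\le C$ such that, for all $f\in\mathcal F_L$ and all collections $\mathcal B$ of squares of levels below $L$,*

$$\sum_{Q\in\mathcal B}|\eta_Q(f)|\le\Xi\,L^{3/4}\Big(\frac1L\sum_{Q\in\mathcal B}|Q|\Big)^{1/6}.$$

*In particular, $\mathrm E\max_{\mathcal F_L}|w(f)|\le CL^{3/4}$.*

**Proof.** Put $V_Q=\theta|Q|^2+\|F_{k+1}-F_k\|_{L^1(Q)}$ and $\xi_Q=|\eta_Q|/\sqrt{V_Q}$. Both depend on $f$ only through the label, and $V_Q\le C\theta|Q|^2m_Q\zeta_Q$.

For large $L$, (N1) gives $\mathrm Ee^{s\xi_Q}\le2e^{s^2}$ for $0\le s\le L$. Hence Lemma 4.2 applies to $\min(\xi_Q,L)^2/8$. The maximum of $(\xi_Q-L)^+$ over all labelled squares has expectation at most $e^{CL-L^2/4}$. It follows that

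$$\mathrm E\max_f\Big(\sum_Q|Q|m_Q^{1/2}\xi_Q^2\Big)^{1/2}\le C\sqrt L.$$

By the Cauchy–Schwarz inequality,

$$\sum_{\mathcal B}|\eta_Q|\le C\sqrt\theta\Big(\sum_Q|Q|m_Q^{1/2}\xi_Q^2\Big)^{1/2}\Big(\sum_{\mathcal B}|Q|m_Q^{1/2}\zeta_Q\Big)^{1/2}.$$

By Hölder's inequality and (4.3), the last sum is at most $CL^{2/3}(\sum_{\mathcal B}|Q|)^{1/3}$. $\square$

## 5. Proof of Theorem 2.1

We first prove matching bounds for graphs in a noise. We then pass to convex bodies, and finally to the random field.

### 5.1. Sufficiency: the upper bound for graphs

**Proposition 5.1.** *In the setting of Section 4, if $\gamma_-<\infty$, then*

$$\limsup_{L\to\infty}\Lambda^{-1}\mathrm E\max_{f\in\mathcal F_L}w(f)\le\tfrac43\gamma_-^{3/4}\sup_{L,\,f\in\mathcal F_L}\Phi(H_I).$$

Fix $\gamma'>\gamma_-$ and $0<\varepsilon<1$ with $(1-\varepsilon)\gamma'>\gamma_-$. Since $\gamma(b)$ is nondecreasing, there are arbitrarily large integers $\ell$ with

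$$\gamma(\ell2^\ell)\le(1-\varepsilon)\gamma'\ell\log2.\tag{5.1}$$

We group the levels in blocks of such a length $\ell$. A large $M$ and a small $\varrho=2^{-\ell_0}$ will be chosen in terms of $\varepsilon$. We let first $L\to\infty$, then $\ell\to\infty$, then $\varepsilon\to0$. In Sections 5.1.1–5.1.3, constants may depend on $\gamma',\varepsilon,M,\varrho$, but not on $\ell$ or $L$.

Put

$$c=(32/3)^{1/3}\gamma'\log2,\qquad\nu_k=\Big(\frac{4c}3\Big(1+\varepsilon-\frac kL\Big)\Big)^{3/4},$$

$$\delta_Q(f)=\Phi(H_Q+\varepsilon\,\mathrm{Id})-\langle\Phi(H_{k+\ell}+\varepsilon\,\mathrm{Id})\rangle_Q\ge0.$$

#### 5.1.1. Good squares

Call a square $Q$ of level $k\le L-\ell$ *good* for $f$ if

$$m_Q\le M,\qquad e_i(Q)\le M\theta^2i^3\ \text{ for all }i\ge1,\qquad e_{3\ell}(Q)\le M\theta^2\ell.$$

For such a square, define functions on $I$ by

$$u(y)=\frac{(f-P_Q)(x_Q+ry)}{\theta r^2},\qquad u_i(y)=\frac{(F_{k+i}-P_Q)(x_Q+ry)}{\theta r^2}.$$

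Let $U_i$ be the level $i$ average of $D^2u$, and put $A=D^2P_Q+\varepsilon\,\mathrm{Id}$. For large $L$, the matrix $A$ lies in a fixed compact set of positive definite matrices.

We have $|U_0|\le C$, and $\|U_i\|_1\le Ci^{3/2}$ for $i\ge1$ by (4.2). Since $U_{3\ell}$ is constant on squares of a fixed size, $\theta U_{3\ell}\to0$ uniformly as $L\to\infty$. Taylor's formula for $\Psi$ and $\Phi$ therefore gives

$$\|U_i\|_2\le C\sqrt\ell\quad(i\le3\ell),\qquad\theta^{-2}\delta_Q(f)=\int_Iq_A(U_\ell-U_0)+o(1).\tag{5.2}$$

By (4.4),

$$\|u\|_1+\|u_i\|_1\le C,\qquad\|u-u_\ell\|_1\le C4^{-\ell}\sqrt\ell.\tag{5.3}$$

Each $u_i$ is specified by $6\cdot4^i$ integers of size at most $C16^i$. So it belongs to a set that is independent of $L$, $Q$ and $f$, and whose cardinality has logarithm at most $C(i+1)4^i$.

#### 5.1.2. Smoothing

Let $I^\circ=[\varrho,1-\varrho]^2$. We construct $g\in C_c^\infty((0,1)^2)$ with

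$$\|g-u_\ell\|_{L^1(I^\circ)}\le C4^{-\ell}\sqrt\ell\log^2\ell,\qquad\|D^2g\|_2\le C\sqrt\ell,\qquad\|D^3g\|_2\le C2^\ell\sqrt\ell,\tag{5.4}$$

$$\int q_A(D^2g)\le\theta^{-2}\delta_Q(f)+o(\ell).\tag{5.5}$$

Let $\phi$ be a standard nonnegative radial mollifier of radius $h=2^{-\ell}\log\ell$. Put $v=u*\phi$ on $I'=[\varrho/2,1-\varrho/2]^2$. Then

$$D^2v=U_\ell*\phi+(U_{3\ell}-U_\ell)*\phi+\sum_{i>3\ell}(U_i-U_{i-1})*\phi.$$

A function with mean zero on each square of level $i$ is the divergence of a vector field whose $L^p$ norm is at most $C2^{-i}$ times that of the function. By Young's inequality, the second term thus has $L^2$ norm at most $C\sqrt\ell/\log\ell$. The third has $L^2$ norm at most $Ch^{-2}\sum_{i>3\ell}2^{-i}i^{3/2}=o(1)$. Hence, on $I'$,

$$\|D^2v-U_\ell*\phi\|_2=o(\sqrt\ell),\qquad\|D^2v\|_2\le C\sqrt\ell.$$

The same decomposition gives $\|D^3v\|_2\le Ch^{-1}\sqrt\ell$.

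Next, $u-v=(\Delta u)*\psi$, where $\psi$ is the fundamental solution of the Laplacian minus its mollification. This kernel is supported in the disc of radius $h$, with $\|\psi\|_1\le Ch^2$ and $\|\nabla\psi\|_1\le Ch$. The decomposition above now gives $\|u-v\|_{L^1(I')}\le Ch^2\sqrt\ell$.

Finally, put $g=\chi v$, where $0\le\chi\le1$ is a fixed smooth cutoff, equal to $1$ on $I^\circ$ and supported inside $I'$. For every $\tau>0$ we have the interpolation inequality $\|v\|_{H^1}\le\tau\|D^2v\|_2+C_\tau\|v\|_1$ on $I'$. So $\|v\|_{H^1}=o(\sqrt\ell)$, and therefore $\|D^2g-\chi D^2v\|_2=o(\sqrt\ell)$. This proves (5.4). Jensen's inequality for $q_A$ and (5.2) prove (5.5).

#### 5.1.3. The gain in one block

Let $Q^\circ\subset Q$ correspond to $I^\circ$. The *core* of $Q$ consists of the dyadic squares in $Q^\circ$ of levels $k+\ell_0,\dots,k+\ell-1$. By (N3), the sum of the links in the core is

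$$\sqrt\theta\,|Q|\,\big(\tilde w_{I^\circ}(u_\ell)-\tilde w_{I^\circ}(u_{\ell_0})\big).$$

Here $\tilde w$ comes from a noise determined by $Q$ and $P_Q$, whose intensity tends to infinity uniformly.

For a given $Q$ and polynomial $P$, put

$$Y(Q,P)=\max_f\Big(\tilde w_{I^\circ}(u_\ell)-\tilde w_{I^\circ}(u_{\ell_0})-\nu_k\theta^{-2}\delta_Q(f)\Big).$$

The maximum is over those $f$ for which $Q$ is good and $P_Q=P$. Pairs with no such $f$ are ignored. We claim that

$$\log\mathrm Ee^{Y(Q,P)}\le c\,\ell\,\nu_k^{-1/3}\Phi(A)+o(\ell).\tag{5.6}$$

The pairs $(u_\ell,u_{\ell_0})$ lie in a fixed finite set and are bounded in $L^1$. By (N2), it suffices to bound $\mathrm EY(Q,P)$ for white noise.

For each possible $u_\ell$, choose an $f$ that produces it with the least $\delta_Q(f)$, and take the corresponding $g$. The resulting family $\mathcal G$ has $\log\#\mathcal G\le C\ell4^\ell$. By (N1) and (5.4), replacing $u_\ell$ by $g$ costs at most $C\ell^{3/4}\log\ell$ in expectation. The term with $u_{\ell_0}$ costs at most $C$. By (5.5) and (N2),

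$$\mathrm EY(Q,P)\le\mathrm E\max_{g\in\mathcal G}\Big(w(g)-\nu_k\int q_A(D^2g)\Big)+o(\ell).$$

Put $\mu=\frac3{32}\nu_k\Phi(A)^{-3}$. By (3.1) and (N3), the expectation on the right is $\mu^{-1/3}$ times the value of the family $\{\mu^{2/3}\hat g\}$. This value is defined as in (2.1), but on a parallelogram of area $1$.

Pack at least $1-\varepsilon$ of $I$ with disjoint copies of this parallelogram, scaled by a small constant $s$. On each copy use the same family, with heights scaled by $s^2$. This multiplies both terms in (2.1) by $s^2$. The product family therefore has the same value multiplied by the covered area. By (5.4), it is $\ell2^\ell$-admissible for large $\ell$. Now (5.1) gives (5.6).

#### 5.1.4. Combining the contributions

By (4.1) and (4.2), the squares that are not good have total area at most $CL/M+\ell$, where $C$ does not depend on $M$.

For each residue $j$ modulo $\ell$, the cores of the good squares with levels congruent to $j$ are disjoint collections. Let $\mathcal B_j$ consist of all remaining squares. The core of $Q$ has total area $(\ell-\ell_0)(1-2\varrho)^2|Q|$. Thus, for suitable $M$ and $\varrho$ and large $\ell$ and $L$,

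$$\frac1\ell\sum_j\sum_{Q\in\mathcal B_j}|Q|\le L\Big(\frac CM+4\varrho+\frac{\ell_0}\ell\Big)+\ell\le\varepsilon L.$$

Split $\sum_Q\eta_Q$ accordingly and average over $j$. Apply Lemma 4.3 to the $\mathcal B_j$. For the cores use (5.6), and apply Lemma 4.2 to $(Y-\log\mathrm Ee^Y)^+$. With $a_k=\int_I\Phi(H_k+\varepsilon\,\mathrm{Id})$, we obtain for all $f$

$$L^{-3/4}\sum_Q\eta_Q(f)\le\sum_{k<L}\Big(\nu_k\frac{a_k-a_{k+\ell}}\ell+\frac cL\nu_k^{-1/3}a_k\Big)+R.$$

Here $R$ does not depend on $f$, and $\mathrm ER\le C\varepsilon^{1/6}+o(1)$ as $L\to\infty$ and then $\ell\to\infty$, with $C$ independent of $\varepsilon$.

The sequence $a_k$ is nonnegative and nonincreasing, and $cL^{-1}\nu_k^{-1/3}=\nu_{k-1}-\nu_k+O(L^{-2})$. Up to $o(1)$, the sum on the right is therefore at most

$$\sum_{0\le k<L+\ell}\big(\nu_k(a_k-a_{k+1})+(\nu_{k-1}-\nu_k)a_k\big)\le\nu_{-1}a_0.$$

Since $(4c/3)^{3/4}=\frac43(\gamma'\log4)^{3/4}$, Proposition 5.1 follows from (4.5) on letting $\varepsilon\to0$ and $\gamma'\downarrow\gamma_-$. $\square$

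### 5.2. Sufficiency: the lower bound for graphs

We perturb a surface one scale at a time, as in [7, 16]. The perturbations are drawn from a nearly optimal admissible family and adapted to the current Hessian.

**Proposition 5.2.** *Let $f_0$ be smooth on $I$ with positive definite Hessian, and let $0<\varepsilon<1$. There is $C_\varepsilon$ with the following property. Let $\mathcal G$ be $b$-admissible with value $v>0$, and put $B=C_\varepsilon(1+1/v)\,b\log b$. Then there are small families $\mathcal F_L$ of smooth functions with positive definite Hessians, equal to $f_0$ near $\partial I$ and tending uniformly to $f_0$, such that*

$$\liminf_{L\to\infty}\Lambda^{-1}\mathrm E\max_{\mathcal F_L}w(f)\ge\frac43\Big(\frac v{\log B}\Big)^{3/4}\Big(\int_I\Phi(D^2f_0)-C_0\varepsilon^{3/4}\Big).$$

*The constant $C_0$ depends only on $f_0$.*

**Proof.** In this proof $C$ may depend on $f_0$ and $\varepsilon$, but not on $\mathcal G$, $b$ or $B$. Terms $o(1)$ refer to $L\to\infty$. Put

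$$\ell=\log_2B,\qquad c=(32/3)^{1/3}\frac v\ell,\qquad\theta=\Big(\frac3{4cL}\Big)^{1/2},$$

$$r_j=\theta^2B^{-j},\qquad\nu_j=\Big(1+\varepsilon-\frac{j\ell}L\Big)^{3/4}.$$

Let $J$ be the largest integer with $r_J\ge2^{-L}$, so that $J\ell\sim L$.

*The construction.* Given $f_j$ with $j<J$, divide $I$ into equal squares whose side is a large, bounded multiple of $r_j$. Call a square *active* if the Hessian $A$ of $f_j$ at its centre has both eigenvalues in $[\varepsilon^4,\varepsilon^{-4}]$.

Pack a fraction at least $1-\varepsilon$ of each active square with disjoint parallelograms $T=x_T+r_j\hat A^{-1/2}I$. Put $\mu_T=\frac3{32}\nu_j\Phi(A)^{-3}$. On $T$, in the coordinate $y\in I$, set

$$f_{j+1}=f_j+\theta r_j^2\mu_T^{-2/3}g_T(y),\qquad g_T\in\mathcal G.$$

Elsewhere put $f_{j+1}=f_j$. By (N3), the change in $w_T$ is $\sqrt\theta\,|T|\mu_T^{-1/3}\tilde w(g_T)$, where for deterministic $f_j$ the functional $\tilde w$ comes from a noise of intensity tending to infinity. Choose $g_T$ to attain

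$$Y_T=\max_{g\in\mathcal G}\Big(\tilde w(g)-\int(\Delta g)^2\Big).$$

The function $f_j$ takes at most $\exp(2(b/B)^2r_j^{-2})$ values. So the possible values of $f_J$ form small families, which tend uniformly to $f_0$.

Since $\mathcal G$ is fixed, both $\|D^2(f_{j+1}-f_j)\|_\infty$ and $r_j\|D^3f_j\|_\infty$ tend to zero uniformly. Thus $D^2f_j$ oscillates by $o(1)$ on each square, and all Hessians remain positive definite.

*The loss of affine area.* Put $a_j=\int_I\Phi(D^2f_j)$ and expand $a_{j+1}$ to second order. Admissibility gives

$$r_j\|D^3f_j\|_2\le\theta\big(Cb/B+o(1)\big),\qquad\|D^2(f_{j+1}-f_j)\|_2\le C\theta\log b.$$

The Hessian of the increment has mean zero on each $T$. In the first-order term we may therefore subtract from $\Phi'(D^2f_j)$ its mean over $T$. By Poincaré's inequality, that term is at most $\theta^2(Cb\log b/B+o(1))$ in absolute value. Evaluating the second-order term by (3.1), we get

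$$w(f_{j+1})-w(f_j)\ge\theta^{-3/2}\nu_j(a_j-a_{j+1})+\sqrt\theta\Big(\sum_T|T|\mu_T^{-1/3}Y_T-\frac{Cb\log b}B-o(1)\Big).\tag{5.7}$$

*The gain.* For each fixed possible $f_j$, the $Y_T$ are independent. Also $\|g\|_1\le C\log b$ on $\mathcal G$. By (N2), with $s=b/B$,

$$\log\mathrm E\exp\Big(s\sum_T\mu_T^{-1/3}(v-Y_T)\Big)\le r_j^{-2}\big(Cs^2\log b+o(1)\big).$$

Sum the exponential moments over all possible $f_j$. This shows that replacing $Y_T$ by $v$ in (5.7) costs, in expectation, another $Cb\log b/B+o(1)$ inside the bracket. Choose $C_\varepsilon$ so that the two errors together are at most $\varepsilon v+o(1)$.

On inactive squares, $\Phi(D^2f_j)\le C_0\varepsilon(1+\Delta f_j)$. Since $\int\Delta f_j=\int\Delta f_0$, we have

$$a_j\le C_0,\qquad\sum_T|T|\Phi(A)\ge a_j-C_0\varepsilon-o(1).$$

Furthermore, $\theta^2v\mu_T^{-1/3}=\Phi(A)(\nu_{j-1}-\nu_j+O(L^{-2}))$ and $J\theta^2v\le1$. Summing (5.7) therefore gives

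$$\theta^{3/2}\,\mathrm Ew(f_J)\ge\mathrm E\sum_{j<J}\big(\nu_j(a_j-a_{j+1})+(\nu_{j-1}-\nu_j)a_j\big)-C_0\varepsilon-o(1).$$

The sum equals $\nu_{-1}a_0-\nu_{J-1}a_J$, which is at least $a_0-C_0\varepsilon^{3/4}-o(1)$. Finally, $\theta^{-3/2}=\frac43(v/\log B)^{3/4}\Lambda$. $\square$

We can now prove the first assertion of Theorem 2.1. If $g\ne0$ is a sufficiently small bump, the family $\{0,g\}$ is $3$-admissible and has positive value. Hence $\gamma(b)\ge\gamma(3)>0$, and for nearly optimal families $\log B\sim\log b$ as $b\to\infty$.

Take $f_0(x)=|x|^2/2$ in Proposition 5.2, so that $H_I=\mathrm{Id}$ throughout $\mathcal F_L$. Comparison with Lemma 4.3 shows that $\gamma_+<\infty$. Comparison with Proposition 5.1 shows that $\gamma_+\le\gamma_-$. The same comparison for the family $\{0,g\}$ shows that $\gamma_->0$. Thus $\gamma$ exists and $0<\gamma<\infty$.

### 5.3. From graphs to convex bodies

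**Proposition 5.3.** (a) *If $\mathcal C\subset\mathcal K(\Omega)$ is closed and the families $\mathcal A_L\subset\mathcal C$ are small, then*

$$\limsup_{L\to\infty}\Lambda^{-1}\mathrm E\max_{K\in\mathcal A_L}W(K)\le\kappa\max_{K\in\mathcal C}\operatorname{as}(K).$$

(b) *For each $\varepsilon>0$ there are small families $\mathcal A_L\subset\mathcal K(\Omega)$ for which the corresponding lower limit is at least $\kappa\operatorname{as}^*(\Omega)-\varepsilon$.*

**Proof.** (a) By compactness and the variance bound in (N2), a local statement suffices. We show that every compact convex $K_0$ has a neighbourhood in which the upper limit is at most $\kappa\operatorname{as}(K_0)+\varepsilon$. Since the families are finite, we may assume by approximation that their members are smooth bodies.

Suppose first that $K_0$ has an interior point. Partition space into finitely many narrow polyhedral cones $U_j$ with vertex at that point. Each $\partial K_0\cap\overline{U_j}$ lies inside a box in which, in suitable orthogonal coordinates, every $K$ near $K_0$ is the epigraph of a uniformly Lipschitz convex function $f_K$. Let $E_j$ be the projection of $\partial K_0\cap\overline{U_j}$ on the base square. Shift that square so that its dyadic grid lines are null for the measure $D^2f_{K_0}$.

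Consider the level $i$ squares that meet the $2^{-i}$-neighbourhood of $E_j$. For $K$ close to $K_0$, the set $(K\triangle K_0)\cap U_j$ lies above them. Use (N2) to remove the restriction to $U_j$, and apply Proposition 5.1, rescaled by (N3), to each square. The contribution of $U_j$ to the upper limit is at most

$$\kappa\sum_{Q\text{ as above}}|Q|\sup_K\Phi\big(\langle D^2f_K\rangle_Q\big).$$

As the neighbourhood of $K_0$ shrinks, these averages converge to those of $D^2f_{K_0}$. As $i\to\infty$, the latter converge almost everywhere to the pointwise Hessian. Their $\Phi$-values are bounded in $L^2$, because $\Phi^2\le\operatorname{tr}$. Thus the bound tends to $\kappa\int_{E_j}\Phi(D^2f_{K_0})$. Summing over $j$ gives $\kappa\operatorname{as}(K_0)$.

If $K_0$ has no interior, use the identity

$$1_K=1_{K+[0,1]e}+1_{K+[-1,0]e}-1_{K+[-1,1]e}$$

for the three coordinate vectors $e$. It expresses $1_K$ as a signed sum of 27 indicators of bodies $K+R$, where the $R$ are fixed boxes. The support function formula gives $\operatorname{as}(K_0+R)=0$. Now apply the first case to $\pm W$.

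(b) Choose a smooth, positively curved $K_0$ in the interior of $\Omega$ with nearly maximal affine area. Choose finitely many disjoint closed patches of $\partial K_0$, each a graph over a square, that carry nearly all of this area. Modify each patch by Proposition 5.2, rescaled, with $v/\log B$ close to $\gamma$. The modified surfaces are closed and positively curved, so they bound convex bodies. These lie in $\Omega$ for large $L$. The product families are small, and the expected gains add. $\square$

### 5.4. Truncation

Put $Z_t(K)=t^{-3/2}S(tK)$ and $n=\lfloor\log_2t\rfloor$. Write $Z_t^Y$ for the same process built from a function $Y$ of the summands. The scale-dependent truncation below follows an idea of Bass [3].

**Lemma 5.4.** *If $\mathrm EX=0$ and $\mathrm EX^2=\sigma^2$, then, for large $t$,*

$$\mathrm E\max_{K\in\mathcal K(\Omega)}|Z_t(K)|\le C\sigma n^{3/4},$$

*where $C$ depends only on $\Omega$. If $X$ is also bounded, then $\mathrm E\sup_K|Z_t(K)-Z_t(\rho_nK)|=O(\sqrt n)$.*

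**Proof.** By symmetrization and scaling, assume that $X$ is symmetric and $\sigma=1$. Let $d(K,K')=|K\triangle K'|^{1/2}$, the canonical metric of white noise. The majorizing measure theorem [19] and Proposition 5.3(a) provide sets $\mathcal M_s\subset\mathcal N_n$ with $\#\mathcal M_s\le2^{2^s}$ and

$$\max_{K\in\mathcal N_n}\sum_s2^{s/2}d(K,\mathcal M_s)\le C\,\mathrm E\max_{\mathcal N_n}W(K)\le Cn^{3/4}.\tag{5.8}$$

For $s\le n$, let $\pi_sK$ be an element of $\mathcal M_s\cup\mathcal N_s$ that is $d$-nearest to $\rho_nK$. Then $d(\pi_sK,\rho_sK)\le C2^{-s/2}$.

Suppose that $Y$ is centred, $|Y|\le u$ and $\mathrm EY^2\le a^2$. Bernstein's inequality shows that, simultaneously for any $e^{C2^s}$ given pairs of Borel sets,

$$|Z_t^Y(K)-Z_t^Y(K')|\le R_s\big(2^{s/2}a\,d(K,K')+2^sut^{-3/2}\big),\tag{5.9}$$

where $P(R_s>x)\le\exp(-x2^s/C)$ for $x\ge C$.

Put $u_s=t^{3/2}2^{-s}n^{-1/2}$ for $0\le s\le n$, and $u_{n+1}=0$. The summands with $|X|>u_0$ contribute at most $Ct^{3/2}/u_0=C\sqrt n$ in expectation. Let

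$$X_s=X1\{|X|\le u_s\},\qquad Y_s=X_s-X_{s+1},\qquad a_s^2=\mathrm EY_s^2.$$

Then

$$Z_t^{X_0}(K)=Z_t^{X_0}(\pi_0K)+\sum_{s=1}^n\big(Z_t^{X_s}(\pi_sK)-Z_t^{X_s}(\pi_{s-1}K)\big)+\sum_{s=0}^n\big(Z_t^{Y_s}(K)-Z_t^{Y_s}(\pi_sK)\big).$$

By (5.8) and (5.9), the first two parts have expected supremum $O(n^{3/4})$.

Consider a term of the last sum with $s<n$. Choose $s'\ge s$ so that $2^{s'-s}$ is within a factor $2$ of $1+a_s\sqrt n$. Pass through $\pi_sK,\rho_sK,\dots,\rho_{s'}K$. There are $O(\log n)$ steps, and by (5.9) each costs at most $C(a_s+n^{-1/2})$.

What remains is bounded by $Z_t^{|Y_s|}$ evaluated on the shell of $\rho_{s'}K$. Its mean is at most $Ct^{3/2}2^{-s'}a_s^2/u_{s+1}\le Ca_s$, and its fluctuation is again controlled by (5.9). Since $\sum a_s^2\le1$, all terms with $s<n$ together contribute $O(\sqrt n\log n)$.

For $Y_n$, start from $\rho_nK$, which is at $d$-distance zero from $\pi_nK$, and continue to $\rho_{2n}K$. At step $s$, each weight $|tK\cap(\mathbf k+[0,1)^3)|$ changes by at most $C2^{n-s}$. Bernstein's inequality therefore gives a cost of $C(2^{(n-s)/2}+n^{-1/2})$. The final remainder is at most $Ct^{3/2}2^{-2n}u_n\le C$. The total is $O(\sqrt n)$. For bounded $X$ and large $t$ we have $Y_n=X$, which proves the second assertion as well. $\square$

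For closed $\mathcal C\subset\mathcal K(\Omega)$, put $M_t(\mathcal C)=\max_{K\in\mathcal C}S(tK)$. We claim that

$$\limsup_{t\to\infty}\frac{\mathrm EM_t(\mathcal C)}{\beta(t)}\le\kappa\sigma\max_{\mathcal C}\operatorname{as},\qquad\lim_{t\to\infty}\frac{\mathrm EM_t(\mathcal K(\Omega))}{\beta(t)}=\kappa\sigma\operatorname{as}^*(\Omega).\tag{5.10}$$

By the first part of Lemma 5.4, we may assume that $X$ is bounded. By the second part and upper semicontinuity, we may restrict attention to families of cardinality $e^{O(t)}$. These are small for $L=\lceil\log_4t\rceil$. By Proposition 5.3, it remains to compare $Z_t$ with $\sigma W$ on such families, where $W$ is white noise.

Divide the lattice into cubes of a large fixed side $p$, and make three replacements.

1. Replace each $X_{\mathbf k}$ by the average over its cube. Only cubes meeting $\partial(tK)$ matter, so the change in $Z_t(K)$ is sub-Gaussian with variance parameter $O(p/t)$. Its expected maximum is $O(\sqrt p)$.
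2. Replace the normalized cube sums by i.i.d. $N(0,\sigma^2)$ variables. By the central limit theorem, they can be coupled with $L^2$ error $\varepsilon_p\to0$. By Lemma 5.4 at scale $t/p$, the cost is at most $C\varepsilon_pn^{3/4}$.
3. Realize the normal variables as normalized integrals of $\sigma W$ over the cubes scaled by $1/t$, and replace the resulting process by $\sigma W(K)$. As in step 1, the cost is $O(\sqrt p)$.

Letting $t\to\infty$ and then $p\to\infty$ proves (5.10).

### 5.5. Almost sure convergence and the limit shape

The Efron–Stein inequality gives $\operatorname{Var}M_t(\mathcal C)\le C\sigma^2t^3$. Hence

$$P\big(|M_t(\mathcal C)-\mathrm EM_t(\mathcal C)|>\varepsilon\beta(t)\big)\le C\varepsilon^{-2}(\log t)^{-3/2}.$$

This is summable along $t=q^j$ for every $q>1$. If $\mathcal C$ is closed under $K\mapsto sK$ for $0\le s\le1$, then $M_t(\mathcal C)$ is nondecreasing in $t$. The Borel–Cantelli lemma, followed by $q\downarrow1$, then shows that (5.10) holds almost surely without the expectations. This proves (2.2).

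Now consider the sets at distance at least $\varepsilon$ from every maximizer of affine area, and let $\mathcal C$ consist of their dilates by factors in $[0,1]$. Upper semicontinuity and $\operatorname{as}(sK)=s^{3/2}\operatorname{as}(K)$ give $\max_{\mathcal C}\operatorname{as}<\operatorname{as}^*(\Omega)$. So, almost surely, no optimal window lies in $\mathcal C$ for large $t$. This proves the assertion about limit points.

### 5.6. Necessity

By the zero–one law, the upper limit in (2.3) is a finite constant. The same then holds for the symmetrized variable $X^s$, with some constant $c_0$.

The variable $X^s1\{|X^s|\le u\}$ is the average of $X^s$ and $X^s(2\cdot1\{|X^s|\le u\}-1)$, and these two have the same law. By (2.2), its standard deviation $\sigma_u$ satisfies $\kappa\sigma_u\operatorname{as}^*(\Omega)\le c_0$ for all $u$. Hence $\mathrm EX^2<\infty$.

Finally, $t^{-3}S(t\Omega)\to|\Omega|\,\mathrm EX$ in probability, so $\mathrm EX=0$. This completes the proof of Theorem 2.1. $\square$

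## 6. Delayed convex windows

For $0<\alpha<1$ and $\mathbf n\in\mathbf Z^3$, with Euclidean norm $\|\mathbf n\|$, define the maximal delayed sum

$$T^*_{\mathbf n}=\max_{K\in\mathcal K(\Omega)}\big|S(\mathbf n+\|\mathbf n\|^\alpha K)\big|.$$

**Theorem 6.1.** *If $\mathrm EX=0$, $\mathrm EX^2=\sigma^2$ and*

$$\mathrm E|X|^{2/\alpha}(\log^+|X|)^{-3/(2\alpha)}<\infty,\tag{6.1}$$

*then*

$$\lim_{\|\mathbf n\|\to\infty}\frac{T^*_{\mathbf n}}{\|\mathbf n\|^{3\alpha/2}(\log\|\mathbf n\|)^{3/4}}=\alpha^{3/4}\kappa\,\sigma\operatorname{as}^*(\Omega)\qquad a.s.$$

*Conversely, if the upper limit is finite with positive probability, then* (6.1) *holds and $\mathrm EX=0$.*

**Proof.** We truncate as in [8, 12]. By the Borel–Cantelli lemmas, (6.1) implies $X_{\mathbf k}/\beta(\|\mathbf k\|^\alpha)\to0$ a.s. If (6.1) fails, these ratios are a.s. unbounded.

Put $t=\|\mathbf n\|^\alpha$. Choose $p\in(2,2/\alpha)$ and $a\in(3/p,3/2)$, and let $u=t^a$. Let $T'_{\mathbf n}$ be the maximum formed from the summands truncated at $u$ and then centred. Since

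$$t^3\,\mathrm E|X|1\{|X|>u\}=o(t^{3/2}),$$

the centring is negligible, and $\mathrm ET'_{\mathbf n}=\mathrm ET^*_{\mathbf n}+o(t^{3/2})$. By (5.10) for $\pm X$ and the variance bound of Section 5.5, $\mathrm ET'_{\mathbf n}/\beta(t)\to\kappa\sigma\operatorname{as}^*(\Omega)$.

Talagrand's concentration inequality, in the form given in [11], yields

$$P(|T'_{\mathbf n}-\mathrm ET'_{\mathbf n}|>y)\le2\exp\Big(-\frac{y^2}{C(t^3+u\mathrm ET'_{\mathbf n}+uy)}\Big).$$

For $y=\varepsilon\beta(t)$ this is at most $2\exp(-c_\varepsilon(\log t)^{3/2})$, which is summable over $\mathbf n$.

The probability that $q$ summands in the window exceed $u$ in absolute value is at most $(Ct^{3-ap})^q$. This is summable for a large fixed $q$. So eventually fewer than $q$ summands are truncated, and each is $o(\beta(t))$. This proves the direct part.

For the converse, every distant unit cube with corner $\mathbf k$ is itself a convex window for some $\mathbf n$ with $\|\mathbf n\|\sim\|\mathbf k\|$. This forces (6.1). The weak law of large numbers then gives $\mathrm EX=0$. $\square$

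## 7. Isotropic discrepancy

Let $|\Omega|=1$, and let $U_1,U_2,\dots$ be independent and uniform in $\Omega$. Put

$$D_N=\sup_{K\in\mathcal K(\Omega)}\big|\#\{i\le N:U_i\in K\}-N|K|\big|.$$

This is the quantity studied in [7, 17].

**Theorem 7.1.** *With the same constant $\kappa$,*

$$\lim_{N\to\infty}\frac{D_N}{N^{1/2}(\log N)^{3/4}}=2^{-3/4}\kappa\operatorname{as}^*(\Omega)\qquad a.s.$$

**Proof.** We treat the two one-sided discrepancies separately. Moving one point changes either of them by at most $1$. By McDiarmid's inequality, a deviation of $\varepsilon N^{1/2}(\log N)^{3/4}$ from the mean has probability at most $2\exp(-2\varepsilon^2(\log N)^{3/2})$. This is summable, so it suffices to find the means.

Replacing $N$ by a Poisson number of points changes the means by $O(\sqrt N)$. We must therefore evaluate $\mathrm E\sup_KW(K)$ for a noise of intensity $N$. Let $L$ be the largest integer with $L^316^L\le N$. Then $\Lambda\sim(\frac12\log N)^{3/4}$, and Proposition 5.3(b) gives the lower bound.

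For the upper bound, apply Proposition 5.3(a) to $\mathcal N_{2L}$. Then pass from $\rho_{2L}K$ to $\rho_sK$, where $s=\lfloor\frac12\log_2N\rfloor$. There are $O(\log L)$ steps, each costing $O(1)$ by (N1). If $A$ is the shell of $\rho_sK$, the remainder is at most $|W(A)|+2\sqrt N|A|$. Its expected maximum is also $O(1)$. $\square$

## 8. Additional remarks

### 8.1. Position and shape

In the LSL for rectangles, the factor $(\log|\mathbf n|)^{1/2}$ comes from exceptional positions of the window, and one obtains an upper limit. In Theorem 6.1, the choice of shape yields the larger factor $(\log\|\mathbf n\|)^{3/4}$ at every position. This is why a true limit exists, and why $\sqrt{1-\alpha}$ is replaced by $\alpha^{3/4}$.

### 8.2. Examples

If $\Omega$ is an ellipsoid, the affine isoperimetric inequality shows that $\Omega$ is the only maximizer of affine area, and $\operatorname{as}^*(\Omega)=\sqrt{12\pi|\Omega|}$. The optimal windows then converge to $\Omega$. If $\Omega$ is a cube, they stay away from $\Omega$ and from every other fixed polytope, since polytopes have zero affine area.

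### 8.3. What is not determined

The constant $\gamma$ is characterized by (2.1), but we do not have it in closed form. For general $\Omega$ we do not claim that the maximizer of affine area is unique. Our lattice results also use the volume weights of Section 2. We have not treated the variant in which each lattice point in the window receives weight one.
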